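\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Rm}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\BB}{{\mathcal B}}

\begin{document}
\title{Global well-posedness of 3D defocusing wave equations with non-radial data in the critical Sobolev space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the defocusing wave equation $\partial_t^2u-\Delta u+|u|^{p-1}u=0$ in $\Rm^3$ is globally well-posed in its critical Sobolev space if $2+\sqrt3<p<5$. We assume no symmetry, smallness or a priori bound. The part of the solution above any fixed frequency satisfies global Strichartz estimates and scatters, and the same is true of all finite-energy solutions. The main tool is a Morawetz estimate of interaction type, which gives a polynomial bound on the total time during which a wave can concentrate anywhere in space.
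\end{abstract}

\section{Introduction}

\subsection{Background and topics}
We consider real-valued solutions of the defocusing wave equation
\begin{equation}\label{CP}
\left\{\begin{array}{ll}\partial_t^2u-\Delta u+f(u)=0,\quad f(u)=|u|^{p-1}u, & (t,x)\in\Rm\times\Rm^3;\\ (u,u_t)|_{t=0}=(u_0,u_1),&\end{array}\right.
\end{equation}
in the energy sub-critical range $3<p<5$. The scaling $u\mapsto\lambda^{2/(p-1)}u(\lambda t,\lambda x)$ preserves the equation and the norm of
\[
\HH^{s}=\dot H^{s}\times\dot H^{s-1}(\Rm^3),\qquad s=\frac32-\frac2{p-1}.
\]
It multiplies the conserved energy
\[
E(u)=\int_{\Rm^3}\Big(\frac12|\nabla_{t,x}u|^2+\frac{|u|^{p+1}}{p+1}\Big)dx
\]
by $\lambda^\kappa$, where $\kappa=\frac{5-p}{p-1}$. The letters $s$ and $\kappa$ keep these meanings throughout.

\paragraph{Data in the critical space} The local theory is due to Lindblad--Sogge \cite{ls}. Data in $\HH^s$ give a unique maximal solution, continuous in $\HH^s$ and depending continuously on the data. On compact subintervals of its lifespan we have $u\in L^{2(p-1)}_{t,x}$, $D^{s-1/2}u\in L^4_{t,x}$ and $D^{s-1/2}f(u)\in L^{4/3}_{t,x}$, where $D=\sqrt{-\Delta}$. At a finite endpoint of the lifespan the $L^{2(p-1)}_{t,x}$ norm diverges.

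It is a well-known conjecture that all these solutions are global and scatter. The difficulty is that their energy may be infinite, and no conserved quantity controls the $\HH^s$ norm. Three kinds of partial results are known.
\begin{itemize}
\item Kenig--Ponce--Vega \cite{kpv} obtain global solutions below the energy space by the truncation method of Bourgain \cite{bourgain}. They need more than the critical regularity. For $p=4$, for example, their threshold is $17/18$, while $s=5/6$. See Roy \cite{roy} for a later improvement in the cubic case.
\item If the $\HH^s$ norm is assumed to stay bounded, the solution is global and scatters. This is due to Shen \cite{shen} for radial data and to Dodson--Lawrie--Mendelson--Murphy \cite{dlmm} in general.
\item Dodson \cite{dodson3,dodson35} proves the conjecture for radial data and $3\le p<5$. A radial wave concentrates at the origin, where the estimate of Morawetz \cite{morawetz} applies.
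\end{itemize}
A non-radial wave may concentrate along an unknown, irregular path. For Schr\"odinger equations one handles this with the interaction Morawetz estimate of Colliander--Keel--Staffilani--Takaoka--Tao \cite{ckstt}. The need for interaction identities adapted to waves was pointed out again recently by Su--Zhao \cite{suzhao}.

\paragraph{Radiation} A finite-energy free wave is determined by its radiation profile $G\in L^2(\Rm\times\mathbb S^2)$. Li--Shen--Wei \cite{lsw} give the explicit formula in all dimensions; in $\Rm^3$ it reads $\frac1{2\pi}\int G(x\cdot\omega+t,\omega)d\omega$. To apply this theory to \eqref{CP} one must know which part of a nonlinear wave becomes free. For finite-energy solutions, Shen \cite{shenext} proves scattering in the exterior of light cones. We are also concerned with the corresponding question in the whole space.

\subsection{Main idea}
After rescaling, $u=v+h$, where the low frequency part $v$ has small energy and the high frequency part $h$ is small in $\HH^s$. We must show that $v$ draws only a bounded amount of energy from $h$, however long we wait. There are three steps.
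\begin{itemize}
\item[(a)] We bound the time during which $v$ concentrates. We join two points of concentration by a straight line and use a Morawetz multiplier centered on this line. The main boundary terms are linear in the velocity of the line, and their coefficient is the gradient of a convex function. A volume argument produces many points at which this gradient is the same. Along such points the boundary terms telescope.
\item[(b)] We prove weighted $L^2$ estimates for free waves, with weight $|v|^{p-1}$, from the energy flux through light cones. By (a), the potential $|v|^{p-1}$ is a small perturbation at a frequency $\mu\ll1$ on each of $O(\mu^{-\gamma})$ time intervals, for an explicit $\gamma$.
\item[(c)] The nonlinearity transfers frequency $\mu$ to frequency $1$ with a gain of almost $\mu^p$. This beats the loss in (b) if $\gamma<2p-1$.
\end{itemize}
The use of gradient images in (a) comes from the Alexandrov maximum principle, and is close in spirit to the compensated integrability of Serre \cite{serre}. In (b) we use the time decomposition of Keel--Tao \cite{keeltao}. Weighted $L^2$ estimates with time-dependent weights go back to Ruiz--Vega \cite{ruizvega}, and Bringmann \cite{bringmann} uses the energy flux to control a rough perturbation. The recursion over frequencies in (c) is modelled on the long-time Strichartz estimates of Dodson \cite{dodsonmass}.

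\subsection{Main results}
We write $u[t]=(u(t),u_t(t))$ and $\HH^\sigma=\dot H^\sigma\times\dot H^{\sigma-1}$. The operators $P_{\le N}$, $P_{>N}$ are Littlewood--Paley projections.

\begin{theorem}[Data in the critical space]\label{main1}
Let $2+\sqrt3<p<5$ and $(u_0,u_1)\in\HH^s$. Then the solution $u$ of \eqref{CP} is defined for all $t\in\Rm$. For every $N>0$ we have
\[
\sup_{t\in\Rm}\Big(E(P_{\le N}u(t))+\|P_{>N}u[t]\|_{\HH^s}\Big)+\|P_{>N}u\|_{L^{2(p-1)}(\Rm\times\Rm^3)}<\infty .
\]
In addition, there are free waves $u^\pm$ with data in $\HH^s+\HH^1$ such that
\[
\lim_{t\to\pm\infty}\|P_{>N}(u-u^\pm)[t]\|_{\HH^s}=0\qquad\text{for every }N>0.
\]
\end{theorem}

\begin{theorem}[Data of finite energy]\label{main2}
Let $2+\sqrt3<p<5$ and let $u$ be a solution of \eqref{CP} with finite energy $E$. Then
\[
\|P_{>N}u\|_{L^8(\Rm\times\Rm^3)}\lesssim E^{1/2}\big(1+E^{1/\kappa}/N\big)^p,\qquad N>0.
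\]
There are finite-energy free waves $u^\pm$ such that $\|P_{>N}(u-u^\pm)[t]\|_{\HH^1}\to0$ as $t\to\pm\infty$, for every $N>0$.
\end{theorem}

\begin{remark}
The regularity in Theorem \ref{main1} is the one dictated by scaling. The range of $p$ contains the quartic equation, which is thus globally well-posed in $\dot H^{5/6}\times\dot H^{-1/6}$.
\end{remark}

\begin{remark}
We do not prove the whole conjecture. The range $3<p\le2+\sqrt3$ is not covered; the restriction enters only at the end of the proof of Lemma \ref{goodbad}. We also do not prove scattering in the full $\HH^s$ norm. By Theorem \ref{main1} and \cite{dlmm}, it can fail only through unbounded growth of this norm at frequencies tending to zero.
\end{remark}

\paragraph{Structure of this work} Section 2 contains the Morawetz estimate and Section 3 the weighted linear estimates. We estimate the nonlinearity in Section 4 and prove both theorems in Section 5.

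\paragraph{Notations} We write $\Box=\partial_t^2-\Delta$. Implicit constants may depend on $p$, but never on the length of the time interval. Frequencies $\mu,\nu,M$ are dyadic. The symbol of $P_{\le\mu}$ is radial, equals $1$ for $|\xi|\le\mu$ and vanishes for $|\xi|\ge2\mu$. We put $P_\mu=P_{\le\mu}-P_{\le\mu/2}$, $P=P_{\le1}$ and $v_\mu=P_\mu v$. The \emph{spectrum} of a function is the support of its Fourier transform in $x$. The norm $\|\cdot\|_q$ is the space-time $L^q$ norm. A \emph{cone} is a set $\Gamma=\{|x-x_0|=|t-t_0|\}$, with the measure $dS\,dt$. Functions on a time interval are extended by zero.

\section{A Morawetz Estimate of Interaction Type}

In this section $3<p<5$. Let $v$ be a real function on $[0,T]\times\Rm^3$ with spectrum in $\{|\xi|\le2\}$, such that $v\in C_tL^{p+1}$, $\nabla_{t,x}v\in C_tL^2$ and
\[
\Box v+f(v)=\EE\in L^\infty_t(L^{(p+1)/p}\cap L^2).
\]

\begin{definition}\label{approx}
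Let $0<\eta\le1$. We call $v$ an approximate solution of size $\eta$ if $E(v(t))\le\eta$ for all $t$ and there are functions $0\le\rho_0\le\rho$ on $[0,T]$, with $\rho_0\le\eta$ and $\int_0^T\rho\le\eta$, such that
\begin{equation}\label{defect}
\Big|\int_{t_1}^{t_2}\!\!\int\chi Z\EE\,dxdt\Big|\le\rho[t_1,t_2]\doteq\int_{t_1}^{t_2}\rho\,dt+\rho_0(t_1)+\rho_0(t_2)
\end{equation}
for all $t_1<t_2$, all $Z\in\{v,v_t,\partial_1v,\partial_2v,\partial_3v\}$, and all $\chi(t,x)$ with spectrum in $\{|\xi|\le1/8\}$ and $|\chi|+|\chi_t|\le1$.
\end{definition}

\subsection{Conservation laws and flux}
Fix an even function $\varrho\simeq\langle x\rangle^{-4}$ with integral $1$ and spectrum in $\{|\xi|\le1/8\}$. For instance, normalize $|\psi|^2*\langle x\rangle^{-4}$, where $\hat\psi$ is a radial bump with small support. We write $\overline w=\varrho*w$. Since $\int\chi\overline w=\int\overline\chi w$, inequality \eqref{defect} controls $\iint\chi\overline{Z\EE}$ whenever $\overline\chi$ and $\partial_t\overline\chi$ are bounded, with no condition on the spectrum of $\chi$. If $w$ has spectrum in $\{|\xi|\le2\}$ and $q\ge1$, a Schwartz reproducing kernel gives
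\begin{equation}\label{reproduce}
|w|^q+|\nabla w|^q\lesssim\overline{|w|^q}.
\end{equation}
Define
\[
\Phi=\frac{|v|^{p+1}}{p+1},\quad e=\frac{v_t^2+|\nabla v|^2}2+\Phi,\quad m=-v_t\nabla v,\quad L=v_t^2-e.
\]
A direct calculation gives
\begin{align}
&\partial_te+\operatorname{div}m=v_t\EE,\qquad\partial_tm+\operatorname{div}(\nabla v\otimes\nabla v)+\nabla L=-\EE\nabla v;\label{laws}\\
&L=\tfrac14\Box(v^2)+\tfrac{p-1}2\Phi-\tfrac12v\EE.\label{lagrangian}
\end{align}
These identities persist after convolution with $\varrho$. So does the dominant energy condition
\[
e-\omega\cdot m-n\cdot m+(\omega\cdot\nabla v)(n\cdot\nabla v)+(\omega\cdot n)L\ge0,\qquad|\omega|,|n|\le1.
\]
Thus, if $|\omega|\le1$, $0\le\chi\le1$ and $|\nabla\chi|\le\chi_t\lesssim1$, then
\begin{equation}\label{speed}
\Big[\int\chi\,(\overline e-\omega\cdot\overline m)\,dx\Big]_{t_1}^{t_2}\ge-C\rho[t_1,t_2].
\end{equation}
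The time-reversed statement holds as well.

\begin{lemma}\label{flux}
Let $v$ be an approximate solution of size $\eta$, $Z\in\{v,v_t,\partial_jv\}$ and $\Gamma$ be a cone. Then
\begin{equation}\label{globalflux}
\|Z\|_\infty^{p+1}+\int_\Gamma|Z|^{p+1}\lesssim\eta.
\end{equation}
If $R\ge1$, $2R\le t\le T-2R$ and $Q_R(t,x)=[t-R,t+R]\times B(x,R)$, then
\begin{equation}\label{localflux}
\int_{\Gamma\cap Q_R(t,x)}|v|^{p+1}\lesssim\int_{B(x,4R)}\overline e(t)+\rho(t)+\int_{t-2R}^{t+2R}\rho.
\end{equation}
\end{lemma}
\begin{proof}
The $L^\infty$ bound is Bernstein's inequality. We treat the two halves of $\Gamma$ separately. Let $\chi$ be the indicator function of the side of this half-cone which shrinks as time increases. The integrals of $\varrho$ over spheres are uniformly bounded, so $|\partial_t\overline\chi|\lesssim1$. Integrating the averaged energy identity against $\chi$ gives $\int(\overline e-n\cdot\overline m)\lesssim\eta$ on the half-cone, where $n$ is the velocity of its generators. By \eqref{reproduce},
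\[
\overline e-n\cdot\overline m\gtrsim|v_t+n\cdot\nabla v|^2+|v|^{p+1}+|\nabla v|^{p+1}\gtrsim|Z|^{p+1}.
\]
This proves \eqref{globalflux}.

For \eqref{localflux}, multiply $\chi(t',x')$ by a non-increasing function of $|x'-x|+|t'-t|$ which equals $1$ below $3R$ and $0$ above $4R$. Integrate from $t$ to a time in $[t+R,t+2R]$ at which $\rho$ is at most its average over that interval. This bounds the part with $t'\ge t$. The other part follows by time reversal.
\end{proof}

\subsection{The time of concentration}

\begin{proposition}\label{count}
There is $C_0=C_0(p)$ with the following property. Let $v$ be an approximate solution of size $1$, let $0<g\le b\le1$ and
\[
R\ge C_0\max\big\{g^{-2/\kappa},\ (gb)^{-\frac{p+1}{5-p}}\big\}.
\]
Then there is a set of times $\BB$ with $|\BB|\lesssim R\,b^{-4}g^{-1}$ such that, for all $t\in[0,T]\setminus\BB$ and all $x\in\Rm^3$,
\begin{equation}\label{alternative}
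\int_{B(x,R)}|v(t)|^{p+1}\le g\qquad\text{or}\qquad\sup_\Gamma\int_{\Gamma\cap Q_R(t,x)}|v|^{p+1}\le b.
\end{equation}
\end{proposition}

\begin{proof}
Let $\eps>0$ be a small constant. The constants in Steps 1--4 do not depend on it. We take $C_0\ge100$ so large that
\begin{equation}\label{Rlarge}
R^{-\kappa}\le\eps^2g^2,\qquad\alpha^2\doteq R^{-\frac{5-p}{p+1}}\le\eps gb.
\end{equation}
Let $\BB_0$ consist of the times within $2R$ of $\{0,T\}$ and the times with $\rho(t)+\int_{t-2R}^{t+2R}\rho>\eps g$. Then $|\BB_0|\lesssim R/(\eps g)$. Among the times outside $\BB_0$ at which \eqref{alternative} fails for some $x$, choose a maximal $100R$-separated family $t_1<\dots<t_J$, with corresponding points $x_j$. It suffices to show that $J\lesssim b^{-4}g^{-1}$.

Put $B_j=B(x_j,4R)$, $E_j=\int_{B_j}\overline e(t_j)$ and $\omega_j=E_j^{-1}\int_{B_j}\overline m(t_j)$. By \eqref{localflux}, \eqref{reproduce} and $e-|m|\ge\Phi$, we have
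\begin{equation}\label{event}
E_j\gtrsim b,\qquad E_j(1-|\omega_j|)\gtrsim g.
\end{equation}

\emph{Step 1. A long chain.} Define a partial order by $j\prec k$ if $j<k$ and $|x_k-x_j|\le\frac98(t_k-t_j)$. Consider an antichain, relabelled $1,\dots,K$. Then $|x_k-x_j|\ge t_k-t_j+12R$ for $j<k$. Let $\theta$ be smooth and non-decreasing, equal to $0$ below $4$ and to $1$ above $5$. For $t_k\le t\le t_{k+1}$ put
\[
\chi_k=\theta\Big(R^{-1}\min_{j\le k}\big(|x-x_j|-(t-t_j)\big)\Big).
\]
By the time reverse of \eqref{speed}, $\int\chi_k\overline e$ increases by at most $C\rho[t_k,t_{k+1}]$ on this interval. At time $t_{k+1}$ we have $\chi_k-\chi_{k+1}\ge1_{B_{k+1}}$. Therefore $\sum E_k\lesssim1+K\eps g$, and \eqref{event} gives $K\lesssim1/b$. By Dilworth's theorem, a finite ordered set whose antichains have at most $K$ elements is a union of $K$ chains. Hence there is a chain with $\gtrsim bJ$ elements.

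\emph{Step 2. A common gradient.} Let $a_R(z)=(R^2+|z|^2)^{1/2}$ and
\[
\Xi_j(y)=\int\nabla a_R(y-x)\,\overline e(t_j,x)\,dx.
\]
This map takes values in the closed unit ball. Its derivative is symmetric and is $\gtrsim(b/R)\,\mathrm{Id}$ on $B(x_j,R)$. Thus it is injective on this ball, and the image has volume $\gtrsim b^3$. Some point $\xi$ therefore lies in the images of $\gtrsim b^4J$ members of the chain. We keep only these members and choose $y_j\in B(x_j,R)$ with $\Xi_j(y_j)=\xi$.

For $\ell\in\Rm^3$ define, with $a_R=a_R(x-y_j)$ and at time $t_j$,
\[
G_j(\ell)=\int\nabla a_R\cdot\overline m\,dx-\frac12\int\big(\Delta a_R-\nabla^2a_R(\ell,\ell)\big)\overline{vv_t}\,dx.
\]
Since $p<5$, H\"older's inequality gives, at all times and for any center,
\begin{equation}\label{hardy}
\int a_R^{-2}\,\overline{v^2}\,dx\lesssim\alpha^2,\qquad\int a_R^{-1}|\overline{vv_t}|\,dx\lesssim\alpha.
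\end{equation}
In particular $|G_j(\omega_j)|\lesssim1$. We claim that any two consecutive members, which we label $1$ and $2$, satisfy
\begin{equation}\label{claim}
G_2(\omega_2)-G_1(\omega_1)\ge cg-C\int_{t_1}^{t_2}\rho.
\end{equation}
Summing \eqref{claim} along the chain gives $b^4Jg\lesssim1$, as required.

\emph{Step 3. The multiplier.} Let $\ell=(y_2-y_1)/(t_2-t_1)$, so that $|\ell|\le5/4$. For $t_1\le t\le t_2$ put
\[
R(t)=R+\eps g\min\{t-t_1,t_2-t\},\qquad a(t,x)=a_{R(t)}\big(x-y_1-(t-t_1)\ell\big),
\]
and $\mathcal M(t)=\int(\nabla a\cdot\overline m+a_t\overline e)\,dx$. We calculate separately on the two halves of $[t_1,t_2]$, where $R(t)$ is affine. With $Y=(-v_t,\nabla v)$, the identities \eqref{laws} give
\begin{equation}\label{morawetz}
\mathcal M'=\int\Big(\nabla_{t,x}^2a:\overline{Y\otimes Y}+(\Delta a-a_{tt})\overline L+a_t\overline{v_t\EE}-\nabla a\cdot\overline{\EE\nabla v}\Big)dx.
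\end{equation}
The function $a$ is the length of an affine map into $\Rm^4$, whose derivative in the direction $Y$ is $(\nabla v+\ell v_t,-R'v_t)$. Hence $\nabla^2_{t,x}a\ge0$ everywhere, and wherever $a\lesssim R$ we have
\[
\nabla^2_{t,x}a:\overline{Y\otimes Y}\ge R^{-1}\Big(c\,\overline{|\nabla v+\ell v_t|^2}-C\eps^2g^2\,\overline e\Big).
\]
Moreover $\Delta a-a_{tt}\ge(2-|\ell|^2-\eps^2g^2)/a\ge1/(3a)$. We also have the pointwise identity
\[
e_\ell\doteq(1+|\ell|^2)e-2\ell\cdot m=|\nabla v+\ell v_t|^2+2\Phi+(1-|\ell|^2)L.
\]
Let $\phi_1\ge0$ be a smooth bump at scale $R$, equal to $1$ on $[t_1+R,t_1+2R]\times B(x_1,7R)$ and supported in $(t_1,t_1+3R)\times B(x_1,8R)$. Define $\phi_2$ in the same way in the past of $(t_2,x_2)$. For a small constant $c_1$ put
\[
\phi=c_1R^{-1}(\phi_1+\phi_2),\qquad q=\Delta a-a_{tt}-(1-|\ell|^2)\phi.
\]
Then $q\simeq a^{-1}$, $|q_t|\lesssim a^{-2}$ and $|\Box q|\lesssim a^{-3}$. The sum of the first two terms in the integrand of \eqref{morawetz} is at least
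\[
\phi\,\overline{e_\ell}+q\overline L-2\phi\overline\Phi-C\eps^2g^2\phi\,\overline e.
\]
We insert \eqref{lagrangian} and integrate by parts. If $c_1$ is small, the function
\[
\widetilde{\mathcal M}=\mathcal M-\frac12\int q\,\overline{vv_t}\,dx+\frac14\int q_t\,\overline{v^2}\,dx
\]
satisfies
\begin{equation}\label{modified}
\widetilde{\mathcal M}'\ge\int\Big(\phi\,\overline{e_\ell}+\frac{c\overline\Phi}a-\frac{C\overline{v^2}}{a^3}-C\eps^2g^2\phi\,\overline e+a_t\overline{v_t\EE}-\nabla a\cdot\overline{\EE\nabla v}-\frac q2\overline{v\EE}\Big)dx.
\end{equation}

\emph{Step 4. Proof of the claim.} We integrate \eqref{modified} over $[t_1,t_2]$ and consider each term.

Since $\overline{v^2}\lesssim\overline\Phi^{2/(p+1)}$, Young's inequality shows that the second and third terms together are at least $-Ca^{-4-\kappa}$. By \eqref{Rlarge},
\[
\iint a^{-4-\kappa}dxdt\lesssim\int R(t)^{-1-\kappa}dt\lesssim\frac{R^{-\kappa}}{\eps g}\le\eps g.
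\]
The fourth term contributes $O(\eps^2g^2)$.

Each of $a_t,\nabla a,q$ is the sum of a bounded function which is Lipschitz in $t$ on $[t_1,t_2]$, and $\eps g$ times a bounded function which is Lipschitz on each half. Since $\rho_0\le1$ and $\rho_0(t_j)\le\eps g$, the terms containing $\EE$ contribute $O(\eps g+\int_{t_1}^{t_2}\rho)$.

For the first term we use \eqref{speed} with $\omega=2\ell/(1+|\ell|^2)$, starting from the ball $B_j$, and average over the final time. As $\overline{e_\ell}\ge0$, we obtain
\[
\frac1R\iint\phi_j\overline{e_\ell}\ge\int_{B_j}\overline{e_\ell}(t_j)-C\eps g-C\int_{t_1}^{t_2}\rho .
\]
By \eqref{event},
\[
\int_{B_j}\overline{e_\ell}(t_j)=E_j\big(|\ell-\omega_j|^2+1-|\omega_j|^2\big)\gtrsim b|\ell-\omega_j|^2+g.
\]

Finally, by \eqref{hardy} and \eqref{Rlarge}, the jump of $\widetilde{\mathcal M}$ at the midpoint is $O(\eps g)$, and
\[
\widetilde{\mathcal M}(t_j)=G_j(\ell)+\ell\cdot\xi+O(\eps g),\qquad j=1,2.
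\]
The terms $\ell\cdot\xi$ cancel. We conclude that
\[
G_2(\ell)-G_1(\ell)\ge cg+cb\sum_{j=1,2}|\ell-\omega_j|^2-C\eps g-C\int_{t_1}^{t_2}\rho.
\]
By \eqref{hardy} and \eqref{Rlarge} again,
\[
|G_j(\ell)-G_j(\omega_j)|\le C\alpha|\ell-\omega_j|\le cb|\ell-\omega_j|^2+C\eps g.
\]
This proves \eqref{claim} if $\eps$ is small.
\end{proof}

\section{Weighted Estimates of Free Waves}

Let $U(t)=e^{\pm itD}\vartheta(D/\mu)$, where $\vartheta\in C_0^\infty(0,\infty)$. Constants may depend on $\vartheta$, and only finitely many choices of $\vartheta$ are used. We say that a family of bounded weights \emph{has constant $K$ at frequency $\mu$} if all its members $W,W'$ satisfy
\begin{equation}\label{kato}
\|WU(t)\varphi\|_2\lesssim K^{1/2}\|\varphi\|_{L^2},\qquad\Big\|W\int_{t'<t}U(t-t')(W'F)(t')dt'\Big\|_2\lesssim K\|F\|_2.
\end{equation}
By the $TT^*$ argument, the second inequality for $|\vartheta|^2$ implies the first for $\vartheta$.

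We use two standard results. The first is the estimate $\|U(t)\varphi\|_4\lesssim\mu^{1/2}\|\varphi\|_{L^2}$ of Strichartz \cite{strichartz}. The second is the Christ--Kiselev lemma \cite{ck}: an integral operator in time which is bounded from $L^{q_1}_t$ to $L^{q_2}_t$, with values in Banach spaces and $q_1<q_2$, remains bounded when its kernel is restricted to $t'<t$.

\subsection{Weights with bounded flux}
The Whitney decomposition writes $\{t'<t\}$ as a disjoint union of dyadic squares $I\times I'$. On a square of side $r$ we have $r\le t-t'\le4r$, and each interval occurs in a bounded number of squares. Let $U_r$ be the part of the retarded operator in \eqref{kato} which comes from the squares of side $r$. By stationary phase its kernel is bounded, for any $n$, by a multiple of
\[
k_r=\frac{\mu^2}{r+\mu^{-1}}\big\langle\mu(|t-t'|-|x-x'|)\big\rangle^{-n}1_{|t-t'|\le4r}.
\]
For a space-time set $\Omega$ put $\sigma_r(\Omega)=\sup_{t,x}\iint_\Omega k_r\,dt'dx'$. The $L^2$ boundedness of $U(t)$ and Schur's test give
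\begin{equation}\label{schur}
\|1_\Omega U_r1_{\Omega'}\|_{L^2\to L^2}\lesssim\min\big\{r,\ \sigma_r(\Omega)^{1/2}\sigma_r(\Omega')^{1/2}\big\}.
\end{equation}
Each level set of $|t-t'|-|x-x'|$ lies in two cones. Hence
\begin{equation}\label{sigma}
\sigma_r(\Omega)\lesssim\frac\mu{r+\mu^{-1}}\sup_\Gamma|\Omega\cap\Gamma|.
\end{equation}
We call $W=|w|^{(p-1)/2}$ a \emph{cone weight} if $|w|\le1$ and $\int_\Gamma|w|^{p+1}\le1$ for all cones $\Gamma$.

\begin{lemma}\label{coneweight}
Let $3<p<5$. The cone weights have constant $\mu^{1/2}$ at every frequency $\mu$.
\end{lemma}
\begin{proof}
For dyadic $A\le1$ let $W_A$ be the restriction of $W$ to $\{A/2<|w|\le A\}$. This set has measure $\lesssim A^{-p-1}$ on each cone. By \eqref{schur} and \eqref{sigma},
\begin{equation}\label{levels}
\|W_AU_rW'_B\|\lesssim\min\Big\{(AB)^{\frac{p-1}2}r,\ \frac\mu{ABr}\Big\},\qquad\sum_r\|W_AU_rW'_B\|\lesssim\mu^{\frac12}(AB)^{\frac{p-3}4}.
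\end{equation}
The last bound is summable over $A,B\le1$.
\end{proof}

For $\varphi$ with spectrum in $\{\mu/2\le|\xi|\le2\mu\}$ we define
\[
\|\varphi\|_{X_\mu}=\sum_{j=0,1}\mu^{-j}\Big(\|\partial_t^j\varphi\|_{L^\infty L^2}+\mu^{-1/2}\|\partial_t^j\varphi\|_4+\mu^{-1/4}\sup_W\|W\partial_t^j\varphi\|_2\Big),
\]
where $W$ runs over the cone weights. Bernstein's inequality and interpolation give
\begin{equation}\label{Lq}
\|\varphi\|_q\lesssim\mu^{3/2-4/q}\|\varphi\|_{X_\mu},\qquad4\le q\le\infty.
\end{equation}
Lemma \ref{coneweight}, the Strichartz estimate, their duals and the Christ--Kiselev lemma yield

\begin{corollary}\label{linear}
If $\varphi$ is as above, $W$ is a cone weight and $\Box\varphi=F_0+F_1+WF_2$, then
\[
\|\varphi\|_{X_\mu}\lesssim\|\varphi[0]\|_{\HH^0}+\mu^{-1}\|F_0\|_{L^1L^2}+\mu^{-1/2}\|F_1\|_{4/3}+\mu^{-3/4}\|F_2\|_2.
\]
\end{corollary}

\subsection{Low frequencies}
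A potential $W^2$ is a small perturbation at frequency $\mu$ when $K\ll\mu$. Lemma \ref{coneweight} does not give this for small $\mu$, and here we use Proposition \ref{count}. From now on $2+\sqrt3<p<5$, $v$ is an approximate solution, and
\[
V=|v|^{p-1}.
\]

\begin{lemma}\label{goodbad}
There are $\eps>0$ and $1<\gamma<2p-1$, depending only on $p$, with the following property. If $v$ has size $1$ and $\mu\le1/2$, then $V=V_1+V_2$ with $V_1,V_2\ge0$, where the spatial translates of $V_1^{1/2}$ have constant $\mu^{1+\eps/2}$ at frequency $\mu$, and
\[
\|V_2\|_{L^1L^\infty}\lesssim\mu^{1-\gamma}.
\]
\end{lemma}
\begin{proof}
For dyadic $A\lesssim1$ put
\begin{align*}
&g=\mu^{2\eps-1}A^2,\qquad b=\mu^{2\eps}\max\{\mu A^{3-p},\ \mu^{-1}A^2\},\\
&R=C_0\max\big\{g^{-2/\kappa},\ (\mu^{4\eps}A^{5-p})^{-\frac{p+1}{5-p}}\big\}.
\end{align*}
Then $g\le b$, $gb\ge\mu^{4\eps}A^{5-p}$ and $b\ge\mu^{2\eps+\kappa}$. If $b\le1$, let $\BB_A$ be the set given by Proposition \ref{count}. Otherwise let $\BB_A=\emptyset$. Define
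\[
\Omega_A=\{(t,x):A/2<|v|\le A,\ t\notin\BB_A\},\qquad V_1=V1_{\bigcup\Omega_A},\qquad V_2=V-V_1.
\]

\emph{Step 1. One level.} Write $r'=r+\mu^{-1}$. We claim that
\begin{equation}\label{improved}
A^{p-1}\sigma_r(\Omega_A)\lesssim\frac{\mu^2g}{A^2}+\frac{\mu b}{A^2r'},\qquad r\le\mu^{-\eps}A^{-2}.
\end{equation}
If $b>1$, this follows from \eqref{sigma} and \eqref{globalflux}. If $b\le1$, then $A^2\le\mu^{1-2\eps}$, so
\[
R\ge C_0\mu^{-4\eps}A^{-p-1}\ge C_0\mu^{-1-2\eps}A^{-2}\ge8r+\mu^{-1-\eps}.
\]
Fix $(t,x)$. The region $|x-x'|>4r+\mu^{-1-\eps}$ contributes $O(\mu^{1+\eps(n-2)}/(A^2r'))$, which is acceptable for large $n$. For the remaining region there are two cases. If the first alternative in \eqref{alternative} holds at $(t',x)$ for all $t'\in[0,T]\setminus\BB_A$ with $|t'-t|\le4r$, then $\Omega_A$ has measure $\lesssim rgA^{-p-1}$ in this region. This gives the first term of \eqref{improved}. Otherwise the second alternative holds at some such $(t',x)$, and the region lies in $Q_R(t',x)$. Arguing as for \eqref{sigma}, we obtain the second term.

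The first term of \eqref{improved} equals $\mu^{1+2\eps}$. The second is either $\mu^{2\eps}/r'\le\mu^{1+2\eps}$ or $\mu^{2+2\eps}/(A^{p-1}r')$. In both cases
\[
A^{p-1}\min\{r,\sigma_r(\Omega_A)\}\lesssim\mu^{1+\eps},\qquad r\le\mu^{-\eps}A^{-2}.
\]
Let $W_A$ be any spatial translate of $V^{1/2}1_{\Omega_A}$, and assume $A^{p-3}\ge\mu^8$. By \eqref{levels}, the values $r\le\mu^2$ and $r\ge\mu^{-\eps}A^{-2}$ contribute $O(\mu^{1+\eps})$ to $\sum_r\|W_AU_rW_A\|$. There are $O(|\log\mu|)$ other values of $r$. By $TT^*$,
\begin{equation}\label{onelevel}
\|W_AU(t)\varphi\|_2^2\lesssim\mu^{1+\eps}|\log\mu|\,\|\varphi\|_{L^2}^2.
\end{equation}

\emph{Step 2. Summation of the levels.} We estimate $\sum_{A,B,r}\|W_AU_rW'_B\|$. By \eqref{levels}, the terms with $\min\{A,B\}^{p-3}<\mu^8$ contribute $O(\mu^2)$. There are $O(|\log\mu|^2)$ other pairs $A,B$. For each of them, the values $r\le\mu^2$ and $r\ge(\mu AB)^{-1}$ contribute $O(\mu^2)$, and $O(|\log\mu|)$ values of $r$ remain.

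On a Whitney square, the operator $W_AU_rW_B'$ is the product of an operator of the form \eqref{onelevel} and the adjoint of another. The squares of a fixed side have bounded overlap in each variable. Hence $\|W_AU_rW'_B\|\lesssim\mu^{1+\eps}|\log\mu|$. The whole sum is $O(\mu^{1+\eps}|\log\mu|^4)$, which proves the statement about $V_1$.

\emph{Step 3. The remainder.} By Proposition \ref{count},
\[
\mu^{-1}\|V_2\|_{L^1L^\infty}\lesssim\mu^{-1}\sum_AA^{p-1}|\BB_A|\lesssim\mu^{-2\eps}\sum_{A:\,b\le1}A^{p-3}R\,b^{-4}.
\]
The sum has $O(|\log\mu|)$ terms. At the cost of a factor $\mu^{-O(\eps)}$, we may calculate its largest term with $\eps=0$. Then $\mu^{1/(p-3)}\le A\le\mu^{1/2}$ and $R\simeq\max\{(A^2/\mu)^{-2/\kappa},A^{-p-1}\}$. The logarithm of the summand is convex in $\log A$ on each side of $A=\mu^{2/(p-1)}$. It therefore suffices to check three values:
\[
\begin{array}{c|c|c|c}
A&b&R&A^{p-3}Rb^{-4}\\\hline
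\mu^{1/(p-3)}&1&\mu^{-2(p-1)/(p-3)}&\mu^{-(p+1)/(p-3)}\\
\mu^{2/(p-1)}&\mu^\kappa&\mu^{-2(p+1)/(p-1)}&\mu^{-(28-4p)/(p-1)}\\
\mu^{1/2}&1&\mu^{-(p+1)/2}&\mu^{-2}
\end{array}
\]
The inequality $\frac{p+1}{p-3}<2p-1$ means $p^2-4p+1>0$, which is our assumption $p>2+\sqrt3$. The inequalities $\frac{28-4p}{p-1}<2p-1$ and $2<2p-1$ also hold in this range. We finish the proof by taking $\eps$ small.
\end{proof}

We fix exponents
\[
\frac{\gamma+1}2<\beta<k<p
\]
and introduce the translation invariant seminorm
\[
\|\psi\|_S=\sup_{y\in\Rm^3}\|V^{1/2}(t,x-y)\psi(t,x)\|_2.
\]
The symbol $\langle V\psi\rangle$ denotes any function of the form
\[
\int V(t,x-y)\,|\psi(t,x-y')|\,d\pi(y,y'),
\]
where $\pi$ is a probability measure. This class is stable under spatial averages, and $\iint\langle V\psi\rangle|\varphi|\le\|\psi\|_S\|\varphi\|_S$. A function bounded by $\langle V\psi\rangle$ is an average of functions bounded by $V(t,x-y)|\psi(t,x-y')|$, so linear estimates apply to it by Minkowski's inequality. By \eqref{globalflux}, if $v$ has size $\eta$, then
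\begin{equation}\label{small}
|Z|^{(p-1)/2}\text{ is }O(\eta^{1/4})\text{ times a cone weight},\qquad Z\in\{v,v_t,\partial_jv\}.
\end{equation}

\begin{proposition}\label{low}
Given $\delta>0$, let $v$ be an approximate solution of sufficiently small size $\eta$. Let $\mu\le2$, let $\varphi$ have spectrum in $\{\mu/2\le|\xi|\le2\mu\}$, and assume $|\Box\varphi|\le\sum_i\langle V\psi_i\rangle+F$. Then
\begin{align*}
\|\varphi\|_S+\mu^{-1}\|\varphi_t\|_S&\le\delta\mu^{-\beta}\Lambda+\delta\sum_i\|\psi_i\|_S,\\
\Lambda&\doteq\|\nabla_{t,x}\varphi\|_{L^\infty L^2}+\mu\sum_i\|\psi_i\|_{L^\infty L^2}+\|F\|_{4/3}.
\end{align*}
\end{proposition}
\begin{proof}
First let $\mu\le\mu_0$, where $\mu_0$ is small, and apply Lemma \ref{goodbad}. Divide $[0,T]$ into $O(\mu^{-\gamma})$ intervals $I$ with $\|V_2\|_{L^1(I;L^\infty)}\le\mu$. Fix a translate of $V$, and consider the corresponding weighted $L^2$ norm of $(\varphi,\mu^{-1}\varphi_t)$ on $I$.

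The weight $V_2^{1/2}$ contributes $O(\mu^{-1/2}\Lambda)$ by H\"older's inequality. For the weight $V_1^{1/2}$ we use Duhamel's formula from the left endpoint of $I$, and split $V=V_1+V_2$ in the source as well.
\begin{itemize}
\item The data and the sources $\langle V_2\psi_i\rangle\in L^1L^2$ contribute $O(\mu^{-1/2}\Lambda)$, by the first inequality in \eqref{kato}.
\item The source $F$ contributes $O(\|F\|_{4/3})$, by the same inequality, the dual Strichartz estimate and the Christ--Kiselev lemma.
\item By the second inequality in \eqref{kato}, the source $\langle V_1\psi_i\rangle$ contributes at most
\[
C\mu^{\eps/2}\int\|V^{1/2}(t,x-y)\psi_i(t,x-y')\|_{L^2(I\times\Rm^3)}\,d\pi_i(y,y').
\]
\end{itemize}
Taking the $\ell^2$ sum over $I$ and using Minkowski's inequality, we obtain the bound
\[
C\mu^{-(\gamma+1)/2}\Lambda+C\mu^{\eps/2}\sum_i\|\psi_i\|_S.
\]
This is sufficient if $\mu_0=\mu_0(\delta)$ is small. For $\mu_0\le\mu\le2$, Corollary \ref{linear} and \eqref{small} give the bound $C(\mu_0)\eta^{1/4}(\Lambda+\sum_i\|\psi_i\|_S)$. This is sufficient if $\eta$ is small.
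\end{proof}

\section{Nonlinear Estimates}

Let $u$ be a solution of \eqref{CP} on $[0,T]$ whose data either lie in $\HH^s$ or have finite energy. In the second case it is classical that $u$ is global and $f(u)\in L^1_{loc}L^2$; see \cite{gv}. We put
\[
v=Pu,\qquad h=u-v,\qquad\EE=\Box v+f(v)=f(v)-Pf(u).
\]
By the Sobolev and Bernstein inequalities, $v$ and $\EE$ have the regularity assumed in Section 2, and $h\in C_t(L^2\cap L^p)$. We have $h=\sum_{M\ge1}h_M$, and $v_\mu=0$ for $\mu>2$. On $[0,T]$ define
\[
\mathcal Y=\sup_{\mu\le2}\mu^\beta\big(\|v_\mu\|_S+\mu^{-1}\|\partial_tv_\mu\|_S\big),\qquad\mathcal X_\sigma=\Big(\sum_{M\ge1}M^{2\sigma}\|h_M\|_{X_M}^2\Big)^{1/2}.
\]
Here $\sigma=s$; for finite-energy data we also allow $\sigma=1$. The quantity $\mathcal Y$ is finite because $V$ is bounded, $T<\infty$ and $\beta>1$. The quantity $\mathcal X_\sigma$ is finite by the local theory and Corollary \ref{linear}. By \eqref{Lq} and the Littlewood--Paley inequality,
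\begin{equation}\label{embed}
\|h\|_{L^\infty L^2}+\|h\|_4+\|h\|_{2(p-1)}+\sup_W\|Wh\|_2\lesssim\mathcal X_s,\qquad\|h\|_8\lesssim\mathcal X_1.
\end{equation}

\subsection{Transfer between frequencies}

\begin{lemma}\label{transfer}
For every dyadic $\mu$ we have
\[
|P_\mu f(v)|\lesssim\sum_{\nu\le2}\min\{1,\nu/\mu\}^k\langle Vv_\nu\rangle.
\]
\end{lemma}
\begin{proof}
Let $w=P_{\le\mu/32}v$. By Jensen's inequality $|w|^{p-1}$ is bounded by a multiple of a spatial average of $V$. Hence $|f(v)-f(w)|\lesssim\sum_{\nu>\mu/32}\langle Vv_\nu\rangle$.

Next we expand $f(w(y))$ about $w(x)$ to order $n=\lceil p\rceil-1\le4$. Since $f^{(n)}$ is globally H\"older continuous with exponent $p-n$, the remainder is $O(|w(y)-w(x)|^p)$. The operator $P_\mu$ annihilates all polynomials in $w$ of degree at most $4$. Thus $|P_\mu f(w)|$ is bounded by a multiple of a spatial average of $|\mu^{-1}\nabla w|^p$. As $k<p$, H\"older's inequality gives
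\[
|\mu^{-1}\nabla w|^p\lesssim\sum_{\nu\le\mu/32}(\nu/\mu)^k|\nu^{-1}\nabla v_\nu|^p.
\]
Finally $|\nu^{-1}\nabla v_\nu|$ is controlled by an average of $|v_\nu|$, and its $(p-1)$-th power by an average of $V$.
\end{proof}

\begin{lemma}\label{XY}
Let $\delta>0$ be small, and let $\eta$ be sufficiently small depending on $\delta$. Assume that $v$ is an approximate solution of size $\eta$ and $\|h\|_{2(p-1)}\le\eta^{1/2}$. Then
\[
\mathcal Y\lesssim\delta(\eta^{1/2}+\mathcal X_s),\qquad\mathcal X_\sigma\lesssim\|h[0]\|_{\HH^\sigma}+\mathcal Y,
\]
with constants independent of $\delta$ and $\eta$.
\end{lemma}
\begin{proof}
Let $H=f(v+h)-f(v)$, so that $|H|\lesssim V|h|+|h|^p$. By Lemma \ref{transfer},
\begin{equation}\label{lowsource}
|\Box v_\mu|\lesssim\sum_{\nu\le2}\min\{1,\nu/\mu\}^k\langle Vv_\nu\rangle+\langle Vh\rangle+F,
\end{equation}
where $\|F\|_{4/3}\le\|h\|_{2(p-1)}^{p-1}\|h\|_4\lesssim\mathcal X_s$. We have $\|v_\nu\|_{L^\infty L^2}\lesssim\eta^{1/2}/\nu$ and $\|v_\nu\|_S\le\nu^{-\beta}\mathcal Y$. Since $1<\beta<k$, Proposition \ref{low} gives $\mathcal Y\lesssim\delta(\eta^{1/2}+\mathcal X_s+\mathcal Y)$. This proves the first inequality.

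For the second we use $\Box h_M=-(1-P)P_M(f(v)+H)$. Let $\tau_y$ be the translation by $y$. The quantity $(|\tau_yv-v|/|y|)^{p-1}$ is controlled by a spatial average of $V$, because $v$ has bounded spectrum. The mean value theorem and Young's inequality therefore give
\[
|\tau_yH-H|\lesssim\langle V\psi_y\rangle+(|h|+|\tau_yh|)^{p-1}\psi_y,\qquad\psi_y=|\tau_yh-h|+|y||h|.
\]
The kernel $K_M$ of $P_M$ has integral zero, so $P_MH=\int K_M(y)(\tau_yH-H)dy$. For any translation invariant lattice seminorm,
\[
\int|K_M(y)|\,\|\psi_y\|\,dy\lesssim\sum_{N\ge1}\min\{1,N/M\}\|h_N\|.
\]
Put $c_M=M^\sigma\|h_M\|_{X_M}$. We use the last inequality for $\|\cdot\|_4$ and $\|\cdot\|_S$, and apply Corollary \ref{linear}, \eqref{small} and Lemma \ref{transfer}. This gives
\begin{align*}
c_M\lesssim{}&\|h_M[0]\|_{\HH^\sigma}+M^{\sigma-\frac34-k}\mathcal Y\\
&+\eta^{\frac12}\sum_{N\ge1}\min\Big\{1,\frac NM\Big\}\Big[\Big(\frac MN\Big)^{\sigma-\frac12}+M^{-\frac12}\Big(\frac MN\Big)^{\sigma-\frac14}\Big]c_N.
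\end{align*}
Since $1/2<\sigma\le1$, the matrix in the last line is bounded on $\ell^2$. We take the $\ell^2$ norm and absorb this term.
\end{proof}

\subsection{The error in the conservation laws}

\begin{lemma}\label{error}
There are bounded functions $0\le\rho_0\le\rho$ on $[0,T]$, whose values at time $t$ depend only on $u[t]$, such that \eqref{defect} holds and
\begin{equation}\label{rho0}
\rho_0(t)\lesssim E(v(t))^{\frac p{p+1}}\|h(t)\|_{L^2}.
\end{equation}
If $v$ is an approximate solution of size $1$, then
\[
\int_0^T\rho\,dt\lesssim\mathcal Y^2+\mathcal X_s^2+\mathcal X_s^{p+1}.
\]
\end{lemma}
\begin{proof}
We write
\[
\EE=(1-P)f(v)-P(f'(v)h)-P\mathcal Q,\qquad|\mathcal Q|\lesssim|v|^{p-2}h^2+|h|^p.
\]
Let $\chi$ and $Z$ be as in Definition \ref{approx} and put $Z'=P_{>1/4}Z$. Then $(1-P)(\chi Z)=(1-P)(\chi Z')$, so that
\begin{align*}
\int\chi Z\EE\,dx={}&\int\chi Z'\,(1-P)f(v)\,dx+\int(1-P)(\chi Z')\,f'(v)h\,dx\\
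&-\int P(\chi Z)\,\mathcal Q\,dx-\int\chi h\,f'(v)Z\,dx.
\end{align*}
Let $w^*=|w|+|K|*|w|$, where $K$ is the kernel of $P$. By Young's inequality, the first three terms are bounded by a multiple of
\[
\rho_1(t)=\sum_Z\int\Big(|Z'||(1-P)f(v)|+(Z')^*V|h|+\big((Z^*)^{p-1}+V\big)h^2+|h|^{p+1}\Big)dx.
\]
In order to have a function which is bounded in time, we use instead the smaller quantity $\rho_1'\lesssim\rho_1$ in which the last two summands are replaced by $Z^*(|v|^{p-2}h^2+|h|^p)$. It still bounds these three terms.

In the fourth term, $f'(v)Z$ is one of $pf(v)$, $\partial_jf(v)$, $\partial_tf(v)$. We expand $h=\sum_{M\ge1}h_M$. The spectrum of $\chi h_M$ lies in $\{M/4\le|\xi|\le4M\}$, so we may replace $f(v)$ by $f_M=(P_{\le4M}-P_{\le M/8})f(v)$. If $Z=v_t$, we then integrate by parts in time. This proves \eqref{defect} with
\[
\rho_0=\sum_M\int|h_M||f_M|\,dx,\qquad\rho=C\rho_1'+C\sum_M\int(|h_M|+|\partial_th_M|)(|f_M|+|\nabla f_M|)\,dx.
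\]
We have $\rho_0\lesssim\|f(v)\|_{L^2}\|h\|_{L^2}$, and \eqref{rho0} follows from Bernstein's inequality. By Lemma \ref{transfer},
\[
|(1-P)f(v)|\lesssim\sum_{\nu\le2}\nu^k\langle Vv_\nu\rangle,\qquad|f_M|+|\nabla f_M|\lesssim M^{1-k}\sum_{\nu\le2}\nu^k\langle Vv_\nu\rangle.
\]
At a fixed time the sums over $\nu$ are bounded in $L^2$, so $\rho$ is bounded on $[0,T]$.

Now let $v$ be an approximate solution of size $1$. We have $\sum_\nu\nu^k\|v_\nu\|_S+\|Z'\|_S\lesssim\mathcal Y$. By \eqref{small} and \eqref{embed},
\[
\int_0^T\rho_1\,dt\lesssim\mathcal Y^2+\mathcal Y\mathcal X_s+\mathcal X_s^2+\mathcal X_s^{p+1},
\]
where we used $4\le p+1\le2(p-1)$. The time integral of the $M$-th remaining term in $\rho$ is $O(M^{1-k}M^{5/4-s}\mathcal X_s\mathcal Y)$. This is summable, because $s>3/4$ and we may choose $k>2$.
\end{proof}

\section{Proof of the Main Theorems}

\begin{proposition}\label{apriori}
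There is $\eta_0=\eta_0(p)>0$ such that, if $u$ is as in Section 4 and
\begin{equation}\label{data}
E(v(0))+\|h[0]\|_{\HH^s}^2\le\eta_0,
\end{equation}
then $v$ is an approximate solution of size $1$ on $[0,T]$ and
\[
\mathcal Y\lesssim1,\qquad\mathcal X_\sigma\lesssim1+\|h[0]\|_{\HH^\sigma}.
\]
The constants are independent of $T$.
\end{proposition}
\begin{proof}
We choose $\delta$ small, then $\eta$ small, and put $\eta_0=\delta^2\eta$. Let $\rho,\rho_0$ be as in Lemma \ref{error}. Assume that on an interval $[0,T']$ we have
\begin{equation}\label{bootstrap}
\sup_tE(v(t))\le\eta,\qquad\int_0^{T'}\rho\,dt\le\eta,\qquad\|h\|_{L^\infty L^2}+\|h\|_{2(p-1)}\le\eta^{1/2}.
\end{equation}
The left sides are continuous in $T'$, and the inequalities are strict for $T'=0$.

By \eqref{rho0}, $\rho_0\le C\eta^{\frac p{p+1}+\frac12}\le\delta^2\eta$. Thus $v$ is an approximate solution of size $\eta$ on $[0,T']$. Lemma \ref{XY} gives $\mathcal Y+\mathcal X_s\lesssim\delta\eta^{1/2}$, and then Lemma \ref{error} gives $\int_0^{T'}\rho\lesssim\delta^2\eta$. Taking $\chi=1$ and $Z=v_t$ in \eqref{defect}, we obtain $E(v(t))\lesssim\delta^2\eta$. In view of \eqref{embed}, all three inequalities in \eqref{bootstrap} are strictly improved if $\delta$ is small. Hence they hold with $T'=T$, and the conclusion follows from Lemma \ref{XY}.
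\end{proof}

\paragraph{Proof of Theorem \ref{main1}} Replace $u$ by $\lambda^{2/(p-1)}u(\lambda t,\lambda x)$ and let $\lambda\to0$. By dominated convergence on the Fourier side, $\|h[0]\|_{\HH^s}\to0$ and $\|v[0]\|_{\HH^\sigma}\to0$ for every $\sigma>s$. Both $1$ and $\frac32-\frac3{p+1}$ exceed $s$, so $E(v(0))\to0$. We may therefore assume \eqref{data}.

Proposition \ref{apriori} applies on every interval $[0,T]$ in the lifespan. By \eqref{embed} and Bernstein's inequality,
\[
\|u\|_{L^{2(p-1)}([0,T]\times\Rm^3)}\lesssim1+T^{\frac1{2(p-1)}}.
\]
Thus $u$ is global forward in time, and the bounds of Proposition \ref{apriori} hold on $[0,\infty)$. By \eqref{lowsource} and Corollary \ref{linear},
\begin{equation}\label{lowX}
\|v_\mu\|_{X_\mu}\lesssim\mu^{-3/4-\beta},\qquad\mu\le2.
\end{equation}
The function $P_{>N}u$ involves only $h$ and finitely many $v_\mu$. The bounds in the theorem now follow from \eqref{Lq} and \eqref{embed}.

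As shown in the proof of Lemma \ref{XY}, the source in the equation of each $v_\mu$ or $h_M$ is the sum of a function in $L^{4/3}_{t,x}$ and an absolutely convergent superposition of functions $WF$, where $W$ is a cone weight and $F\in L^2_{t,x}$. By dominated convergence the corresponding norms on $[t,\infty)$ tend to zero. Corollary \ref{linear} then shows that each $v_\mu$ and each $h_M$ scatters. The scattering data of the $v_\mu$ add up to an element of $\HH^1$, since $E(v(t))$ is bounded. Those of the $h_M$ add up to an element of $\HH^s$, and $h$ scatters in $\HH^s$, since $\mathcal X_s<\infty$ controls the high frequency tail uniformly in time. This defines $u^+$. Negative times follow by time reversal.\qed

\paragraph{Proof of Theorem \ref{main2}} The inequality is invariant under scaling, so we may assume that $E$ is a small constant for which \eqref{data} holds. Proposition \ref{apriori} gives $\mathcal X_1\lesssim1$ on $[0,\infty)$, thus $\|h\|_8\lesssim1$. By \eqref{lowX} and \eqref{Lq} we have $\|v_\mu\|_8\lesssim\mu^{1/4-\beta}\lesssim\mu^{-p}$. Summation over $\mu\gtrsim N$ and time reversal give the estimate. The free waves $u^\pm$ are constructed as above, with $\mathcal X_1$ in place of $\mathcal X_s$.\qed

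\begin{thebibliography}{99}
\bibitem{bourgain} J. Bourgain. ``Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity.'' \textit{International Mathematics Research Notices} 1998: 253--283.
\bibitem{bringmann} B. Bringmann. ``Almost sure scattering for the energy critical nonlinear wave equation.'' \textit{American Journal of Mathematics} 143(2021).
\bibitem{ck} M. Christ and A. Kiselev. ``Maximal functions associated to filtrations.'' \textit{Journal of Functional Analysis} 179(2001): 409--425.
\bibitem{ckstt} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao. ``Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\Rm^3$.'' \textit{Communications on Pure and Applied Mathematics} 57(2004): 987--1014.
\bibitem{dodsonmass} B. Dodson. ``Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d\ge3$.'' \textit{Journal of the American Mathematical Society} 25(2012): 429--463.
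\bibitem{dodson3} B. Dodson. ``Global well-posedness and scattering for the radial, defocusing, cubic nonlinear wave equation.'' \textit{Duke Mathematical Journal} 170(2021); arXiv 1809.08284.
\bibitem{dodson35} B. Dodson. ``Global well-posedness for the radial, defocusing, nonlinear wave equation for $3<p<5$.'' \textit{American Journal of Mathematics} 146(2024).
\bibitem{dlmm} B. Dodson, A. Lawrie, D. Mendelson and J. Murphy. ``Scattering for defocusing energy subcritical nonlinear wave equations.'' \textit{Analysis and PDE} 13(2020): 1995--2090.
\bibitem{gv} J. Ginibre and G. Velo. ``The global Cauchy problem for the non linear Klein-Gordon equation.'' \textit{Mathematische Zeitschrift} 189(1985): 487--505.
\bibitem{keeltao} M. Keel and T. Tao. ``Endpoint Strichartz estimates.'' \textit{American Journal of Mathematics} 120(1998): 955--980.
\bibitem{kpv} C. E. Kenig, G. Ponce and L. Vega. ``Global well-posedness for semi-linear wave equations.'' \textit{Communications in Partial Differential Equations} 25(2000): 1741--1752.
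\bibitem{lsw} L. Li, R. Shen and L. Wei. ``Explicit formula of radiation fields of free waves with applications on channel of energy.'' arXiv 2106.13396.
\bibitem{ls} H. Lindblad and C. Sogge. ``On existence and scattering with minimal regularity for semilinear wave equations.'' \textit{Journal of Functional Analysis} 130(1995): 357--426.
\bibitem{morawetz} C. S. Morawetz. ``Time decay for the nonlinear Klein-Gordon equation.'' \textit{Proceedings of the Royal Society Series A} 306(1968): 291--296.
\bibitem{roy} T. Roy. ``Adapted linear-nonlinear decomposition and global well-posedness for solutions to the defocusing cubic wave equation on $\Rm^3$.'' \textit{Discrete and Continuous Dynamical Systems} 24(2009); arXiv 0710.1115.
\bibitem{ruizvega} A. Ruiz and L. Vega. ``Local regularity of solutions to wave equations with time-dependent potentials.'' \textit{Duke Mathematical Journal} 76(1994): 913--940.
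\bibitem{serre} D. Serre. ``Divergence-free positive symmetric tensors and fluid dynamics.'' \textit{Annales de l'Institut Henri Poincar\'e C} 35(2018): 1209--1234.
\bibitem{shen} R. Shen. ``On the energy subcritical, nonlinear wave equation in $\Rm^3$ with radial data.'' \textit{Analysis and PDE} 6(2013): 1929--1987.
\bibitem{shenext} R. Shen. ``Exterior scattering of non-radial solutions to energy subcritical wave equations.'' arXiv preprint, 2020.
\bibitem{strichartz} R. S. Strichartz. ``Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations.'' \textit{Duke Mathematical Journal} 44(1977): 705--714.
\bibitem{suzhao} Q. Su and Z. Zhao. ``Global well-posedness and scattering for the three-dimensional defocusing cubic Schr\"odinger equation in $H^s$, $s>\frac12$.'' arXiv 2609.24830.
\end{thebibliography}
\end{document}
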